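\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\jv}{\langle v\rangle}

\begin{document}

\title[Stable static solutions for the Einstein--Vlasov system]{Stable static solutions for the spherically symmetric Einstein--Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that isotropic static solutions of the Einstein--Vlasov system with small central redshift are nonlinearly stable under spherically symmetric perturbations. The result covers the King model and the polytropes with exponent $0<k<\frac32$. The perturbed solutions exist for all times and stay close to the static one in $L^1$. Each of these static solutions is the unique minimizer of an energy--Casimir functional at prescribed ADM mass, and a scaling inequality makes the minimizing sequences compact. A bound on the momenta, uniform in time, keeps the flow inside the set on which we minimize. In the last section the same bound gives causal geodesic completeness.
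\end{abstract}

\maketitle

\section{Introduction}

A spherically symmetric collisionless gas in general relativity is described by a density $f(t,x,v)\ge0$ on $\R\times\R^3\times\R^3$ and a metric
$$-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2+r^2d\Omega^2,\qquad r=|x|,$$
which solve the Einstein--Vlasov system
\begin{equation}\label{V}
\partial_tf+e^{\mu-\lambda}\frac{v}{\jv}\cdot\nabla_xf-\big(\dot\lambda w+e^{\mu-\lambda}\mu'\jv\big)\frac xr\cdot\nabla_vf=0,
\end{equation}
\begin{equation}\label{E}
e^{-2\lambda}=1-\frac{2m}{r},\qquad \mu'=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\qquad \mu(t,\infty)=0 .
\end{equation}
Here $\jv=\sqrt{1+|v|^2}$, $w=x\cdot v/r$, the dot and the prime stand for $\partial_t$ and $\partial_r$, and
$$\rho=\int_{\R^3}\jv f\,dv,\qquad p=\int_{\R^3}\frac{w^2}{\jv}f\,dv,\qquad m(t,r)=\int_{|x|\le r}\rho\,dx .$$

Our subject is the stability of the static solutions
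$$f=\varphi\big(1-e^{\mu}\jv/E_0\big),\qquad E_0>0,$$
which model star clusters. Throughout, $\varphi(s)=0$ for $s\le0$, $\varphi$ is strictly increasing on $[0,1]$, and
\begin{equation}\label{phi}
\varphi(s)=s^k\psi(s)\ \text{ on }[0,1],\qquad 0<k<\tfrac32,\quad \psi\in C^1([0,1]),\quad\psi>0 .
\end{equation}
The standard examples are the polytropes $\varphi(s)=s^k$ and the King model $\varphi(s)=e^s-1$. In terms of $y=\ln E_0-\mu$ we have $f=\varphi(1-e^{-y}\jv)$. Thus $\rho=g(y)$ and $p=h(y)$ for two functions $g,h$ determined by $\varphi$, and the system reduces to
\begin{equation}\label{ode}
y'=-\frac{m+4\pi r^3h(y)}{r(r-2m)},\qquad m(r)=4\pi\int_0^rs^2g(y(s))\,ds,\qquad y(0)=\kappa .
\end{equation}
We call $(f_\kappa,\lambda_\kappa,\mu_\kappa)$ the corresponding static solution, see \cite{RR93,RaR}. The redshift from its center to its boundary is $e^\kappa-1$.

The stability question goes back to Zel'dovich and Podurets \cite{ZP} and to Ipser and Thorne \cite{IT}. The rigorous answers we know of concern the linearized system. Had\v zi\'c and Rein \cite{HR1,HR2} proved linear stability for small redshift, and Had\v zi\'c, Lin and Rein \cite{HLR} proved linear instability for large redshift. Nonlinear stability is known for Minkowski space \cite{RR92,FJS,LT}, where the matter disperses, and for Newtonian equilibria \cite{GR,LMR}. For a nontrivial static solution of \eqref{V}--\eqref{E} it has been an open problem; see the review \cite{Rein}. The global existence theorems for small data \cite{RR92} and for outgoing matter \cite{AKR} do not apply near such a solution.

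A second open problem, raised in \cite{AK2} because of its link with the first, is whether static solutions arise as minimizers. Wolansky \cite{W} proposed to minimize a particle-number--Casimir functional at fixed ADM mass. Andr\'easson and Kunze found errors in his argument \cite{AK1}, and later solved the Euler--Lagrange equation by a fixed point method \cite{AK2}.

We solve both problems for small $\kappa$. Put $A=\varphi(1)$ and $\Phi(z)=\int_0^z\varphi^{-1}$ for $z\in[0,A]$. The ADM mass and the energy--Casimir functional are
$$\M(f)=\iint\jv f,\qquad I(f)=\iint\Big(\jv f+e^{\lambda_f}\big(\Phi(f)-f\big)\Big),$$
where $\lambda_f$ is given by \eqref{E}. Both are conserved, and $I-\M$ is a functional of the type used in \cite{W}. To keep $2m/r$ away from $1$ we work in
$$K=\{f\in L^1(\R^6)\text{ spherically symmetric}:\ 0\le f\le A,\ f=0\text{ for }|v|>1\},$$
and for small $M$ we study
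\begin{equation}\label{min}
I_M=\inf\{I(f):\ f\in K,\ \M(f)=M\}.
\end{equation}
Two things could prevent \eqref{min} from yielding a stability theorem:
\begin{itemize}
\item a minimizing sequence could lose part or all of its mass at infinity;
\item a solution could leave $K$, for instance by forming a small black hole at the center.
\end{itemize}

For the first we follow the scheme that Bellazzini and Siciliano \cite{BS} used for the Schr\"odinger--Poisson equation, which is a form of the concentration--compactness principle \cite{L}. The energy splits along a weakly convergent sequence, and a scaling which increases the mass shows that $I_M/M$ is monotone. Together these facts make every minimizing sequence compact. Scaling arguments of this kind are also basic in the Newtonian theory \cite{GR}. In our case a dilation in $x$ alone does the job, because it preserves $K$ and increases $\lambda$.

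\begin{thm}\label{MT1}
Assume \eqref{phi}. There exist $M_1,\kappa_1>0$ such that $\kappa\mapsto\M(f_\kappa)$ is an increasing bijection from $(0,\kappa_1)$ onto $(0,M_1)$. If $0<\kappa<\kappa_1$ and $M=\M(f_\kappa)$, then $f_\kappa$ is the unique minimizer of \eqref{min}, and all minimizing sequences converge to it in $L^1(\R^6)$.
\end{thm}

The second difficulty has no counterpart in \cite{BS}, where the flow is known to be global and the whole constraint set is invariant. We remove it by showing that, when the mass is small, a fast particle escapes before the field can change its energy by much. The argument of Cazenave and Lions \cite{CL} then applies.

Call $\mathring f$ an \emph{admissible datum} if $\mathring f\in C^1_c(\R^6)\cap K$ and $\mathring f=0$ for $|v|\ge\frac12$.

\begin{thm}\label{stabil}
Assume \eqref{phi} and let $0<\kappa<\kappa_1$. For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $\mathring f$ is admissible and $\|\mathring f-f_\kappa\|_1<\eta$, then the solution of \eqref{V}--\eqref{E} with $f(0)=\mathring f$ exists for all $t\in\R$, and
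$$\|f(t)-f_\kappa\|_1+\|\lambda(t)-\lambda_\kappa\|_\infty+\|\mu(t)-\mu_\kappa\|_\infty<\varepsilon\qquad\text{for all }t\in\R .$$
\end{thm}

\begin{remark}
We shall see that $f_\kappa$ has compact support contained in $\{|v|<\frac12\}$. Hence it is an $L^1$ limit of admissible data, by mollification. The perturbation need not have the mass or the Casimirs of $f_\kappa$, and no bound is imposed on its derivatives or on the radius of its support. We do not treat large $\kappa$, nonsymmetric perturbations or asymptotic stability.
\end{remark}

The bound on the momenta combines two earlier ideas. For the spherically symmetric Vlasov--Poisson systems, bounds uniform in time were obtained by integrating a majorant of the force along a trajectory \cite{H,GS}. In general relativity the force contains the pointwise terms $rp$ and $\dot\lambda$, which have no integrable majorant. Andr\'easson \cite{A} removed such terms by means of the second order Einstein equation, in order to prove regularity away from the center. We use that equation to define a boosted frame. In this frame a virial inequality holds up to the center and for all times.

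\subsection{Notation}
A function on $\R^6$ is spherically symmetric if it is invariant under $(x,v)\mapsto(Ox,Ov)$ for $O\in SO(3)$. Double integrals are over $\R^6$ with respect to $dx\,dv$, and $\|\cdot\|_1$ is the norm of $L^1(\R^6)$. We set $L=|x\times v|^2$, so that $|v|^2=w^2+L/r^2$, and
$$j=\int_{\R^3}wf\,dv,\qquad q=\int_{\R^3}\frac{L}{r^2\jv}f\,dv .$$
The letters $c,C$ denote positive constants depending only on $\varphi$. The function $\Phi$ is strictly convex and of class $C^1$, and it satisfies
$$0\le\Phi'\le1,\qquad 0\le\Phi(z)\le z,\qquad\Phi(z)\le Cz^{1+1/k}.$$

\medskip

Section 2 contains the compactness lemma and Section 3 the proof of Theorem \ref{MT1}. Global existence and stability are proved in Section 4. Section 5 applies the bound on the momenta to causal geodesics.

\section{The minimization problem}

For $f\in K$ we have $p+q\le\rho$, $|j|\le\rho$ and $\rho\le\rho_*:=A\int_{|v|\le1}\jv\,dv$. All our estimates of the metric come from the next lemma.

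\begin{lem}\label{bounds}
Let $u$ be a radial function on $\R^3$ with $0\le u\le\rho_*$ and $\int u\le d$, where $d>0$. Put $m_u(r)=\int_{|x|\le r}u$. Then
\begin{equation}\label{b1}
\sup_{r>0}\frac{m_u(r)}r+\int_0^\infty\Big(\frac{m_u}{s^2}+su\Big)ds\le Cd^{2/3},
\end{equation}
\begin{equation}\label{b2}
\int_r^\infty\Big(\frac{m_u}{s^3}+u\Big)ds\le\frac{Cd}{(d^{1/3}+r)^2}\qquad\text{for all }r>0.
\end{equation}
\end{lem}

\begin{proof}
For $s\le d^{1/3}$ use $u\le\rho_*$ and $m_u(s)\le Cs^3$. For $s\ge d^{1/3}$ use $m_u\le d$ and $\int_0^\infty4\pi s^2u\,ds\le d$.
\end{proof}

Fix $M_0>0$ so small that $m/r\le\frac14$ for all $f\in K$ with $\M(f)\le M_0$. We shall decrease $M_0$ finitely many times, in a way that depends only on $\varphi$. For such $f$, \eqref{E} and \eqref{b1} give
\begin{equation}\label{metric}
0\le\lambda_f\le C\M(f)^{2/3},\qquad 0\le-\mu_f\le C\M(f)^{2/3}.
\end{equation}
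In particular $|I(f)|\le C\M(f)$, so $I_M$ is finite for $0\le M\le M_0$, and $I_0=0$. If $f,\tilde f\in K$ have mass at most $M_0$, we may apply \eqref{b1} to $u=\int\jv|f-\tilde f|\,dv$, which dominates the differences of the densities and of the pressures. We obtain
\begin{equation}\label{cont}
\|\lambda_f-\lambda_{\tilde f}\|_\infty+\|\mu_f-\mu_{\tilde f}\|_\infty+|I(f)-I(\tilde f)|\le C\|f-\tilde f\|_1^{2/3}.
\end{equation}

In spherical symmetry, mass that escapes to infinity carries no negative energy. The strict subadditivity condition of \cite{L,BS} therefore takes the form \eqref{sub} below.

\begin{lem}\label{main-abs}
Let $0<M<M_0$ and assume that
\begin{equation}\label{sub}
I_M<I_{M'}\qquad\text{for all }0\le M'<M .
\end{equation}
If $\{f_n\}\subset K$ satisfies $\M(f_n)\to M$ and $I(f_n)\to I_M$, then a subsequence converges in $L^1(\R^6)$ to a minimizer of \eqref{min}.
\end{lem}

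\begin{proof}
Along a subsequence, $f_n\to\bar f$ weakly-$*$ in $L^\infty$, with $\bar f\in K$ and $M':=\M(\bar f)\le M$. The mass functions $m_n$ converge pointwise to the mass function $\bar m$ of $\bar f$. They are uniformly Lipschitz on bounded intervals, and $m_n(r)/r\le\min\{Cr^2,M_0/r\}$. Hence $\lambda_{f_n}\to\bar\lambda:=\lambda_{\bar f}$ uniformly on $(0,\infty)$.

Define
$$Q(f)=\iint\Big((\jv-1)f+e^{\bar\lambda}\Phi(f)\Big),\qquad T(f)=-\iint(e^{\bar\lambda}-1)f .$$
Then $I(\bar f)=Q(\bar f)+T(\bar f)$ and $I(f_n)=Q(f_n)+T(f_n)+o(1)$. Since $e^{\bar\lambda}-1$ is bounded and vanishes at infinity, $T(f_n)\to T(\bar f)$. We thus have the splitting
\begin{equation}\label{split}
I(f_n)=I(\bar f)+Q(f_n)-Q(\bar f)+o(1).
\end{equation}
The integrand of $Q$ is nonnegative and convex in $f$. Restricting it to $|x|\le R$ and then letting $R\to\infty$, we get $\liminf Q(f_n)\ge Q(\bar f)$. Therefore
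$$I_{M'}\le I(\bar f)\le I_M .$$
By \eqref{sub} this forces $M'=M$. So $\bar f$ is a minimizer, and $Q(f_n)\to Q(\bar f)$ by \eqref{split}.

It remains to prove strong convergence. The mass of $f_n$ in $\{|x|>R\}$ tends to $M-\bar m(R)$, which is small for large $R$. Hence $\{f_n\}$ is tight and converges weakly in $L^1$. It follows that
$$\iint e^{\bar\lambda}\Big(\Phi(f_n)-\Phi(\bar f)-\Phi'(\bar f)(f_n-\bar f)\Big)\to0 .$$
The integrand is nonnegative. By strict convexity of $\Phi$ on $[0,A]$, for each $\varepsilon>0$ it is bounded below by a positive constant on $\{|f_n-\bar f|\ge\varepsilon\}$. Thus $f_n\to\bar f$ in measure. As the sequence is tight and uniformly bounded, it converges in $L^1$.
\end{proof}

\section{Proof of the main theorem}

We first verify \eqref{sub}, then identify the minimizers, and finally show that there is only one.

\begin{lem}\label{scaling}
For $0<M\le M_0$ we have $I_M<0$. For $0<M'<M\le M_0$ we have
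$$I_M\le\frac M{M'}\,I_{M'}<I_{M'} .$$
\end{lem}

\begin{proof}
For small $\varepsilon>0$ let $f=\varepsilon^{2k}$ on $\{|x|\le R,\ |v|\le\varepsilon\}$ and $f=0$ elsewhere, with $R$ chosen so that $\M(f)=M$. Then $f\in K$ and $R\le CM^{1/3}\varepsilon^{-1-2k/3}$. On the support of $f$ we have $\jv-1\le\varepsilon^2$ and $\Phi(f)\le C\varepsilon^2f$. Since $e^\lambda-1\ge m/r$,
$$\iint(e^\lambda-1)f\ge\frac1{\sqrt2}\int_0^R\frac{mm'}r\,dr\ge\frac{M^2}{2\sqrt2\,R}.$$
Therefore
$$I(f)\le CM\varepsilon^2-cM^{5/3}\varepsilon^{1+2k/3},$$
which is negative for small $\varepsilon$ because $k<\frac32$.

Now let $f\in K$ have mass $M'$. Put $\theta=(M/M')^{1/3}>1$ and $f^\theta(x,v)=f(x/\theta,v)$. Then $f^\theta\in K$ and $\M(f^\theta)=M$. The value of $m/r$ for $f^\theta$ at $\theta r$ is $\theta^2$ times its value for $f$ at $r$. Hence $\lambda_{f^\theta}(\theta r)\ge\lambda_f(r)$. As $\Phi(f)-f\le0$, we get
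$$I(f^\theta)=\theta^3\iint\Big(\jv f+e^{\lambda_{f^\theta}(\theta r)}\big(\Phi(f)-f\big)\Big)\le\theta^3I(f).$$
Take the infimum over $f$ and use $I_{M'}<0$.
\end{proof}

The next result shows that the constraints $f\le A$ and $|v|\le1$ are inactive at a minimizer.

\begin{prop}\label{EL}
Let $M_0$ be small enough, let $0<M<M_0$, and let $f$ be a minimizer of \eqref{min}. Then $f=\varphi(1-e^{-y}\jv)$ a.e., where $y$ solves \eqref{ode} with $0<\kappa\le CM^{2/3}$. Moreover $f$ vanishes for $|v|\ge CM^{1/3}$, and $CM^{1/3}<\frac12$.
\end{prop}

\begin{proof}
Write $\lambda=\lambda_f$, $\mu=\mu_f$, and set
$$b(r)=\int_{\R^3}\big(f-\Phi(f)\big)dv,\qquad S(r)=4\pi\int_r^\infty se^{3\lambda}b\,ds .$$
Since $0\le b\le\rho$, \eqref{b1} gives $0\le S\le CM^{2/3}$.

Let $\tilde f\in K$ have mass $M$. The segment from $f$ to $\tilde f$ lies in the constraint set. Along it, the derivative of $e^\lambda$ at $f$ is $e^{3\lambda}(\tilde m-m)/r$. Differentiating $I$ and using Fubini's theorem, we find
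\begin{equation}\label{vi}
\iint G\,(\tilde f-f)\ge0,\qquad G:=(1-S)\jv+e^\lambda\big(\Phi'(f)-1\big).
\end{equation}
Let $\omega$ be the essential supremum of $G/\jv$ on $\{f>0\}$. We claim that $G\ge\omega\jv$ a.e.\ on $\{f<A,\ |v|\le1\}$. Otherwise there are $\omega_1<\omega_2$, $\varepsilon>0$ and spherically symmetric sets of finite positive measure
$$U_1\subset\{f\le A-\varepsilon,\ |v|\le1,\ G\le\omega_1\jv\},\qquad U_2\subset\{f\ge\varepsilon,\ G\ge\omega_2\jv\}.$$
Moving a small amount of mass from $U_2$ to $U_1$ then contradicts \eqref{vi}.

Put $Y(r)=e^{-\lambda}(1-\omega-S)$. We have shown that, a.e.\ on $\{|v|\le1\}$,
\begin{equation}\label{kkt}
\Phi'(f)\ge1-Y\jv\ \text{ if }f<A,\qquad\Phi'(f)\le1-Y\jv\ \text{ if }f>0 .
\end{equation}
As $r\to\infty$, $Y\to1-\omega$. If $\omega>0$, then \eqref{kkt} bounds $f$ below by a positive constant for all large $r$ and small $|v|$. This is impossible, because the mass is finite. So $\omega\le0$ and
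$$Y\ge e^{-\lambda}(1-S)\ge1-CM^{2/3}>0 .$$
Since $\Phi'(A)=1$, \eqref{kkt} now gives $f<A$ and $f=\varphi(1-Y\jv)$ on $\{|v|\le1\}$. The right-hand side vanishes for $|v|\ge CM^{1/3}$, and $CM^{1/3}<\frac12$ if $M_0$ is small. The formula therefore holds for all $v$. In particular $\rho$, $p$ and $b$ are continuous.

We next show that $Y$ is a multiple of $e^\mu$. Let $\Phi^*(s)=\int_0^s\varphi$. With $s=1-Y\jv$ we have $\Phi(f)=sf-\Phi^*(s)$, that is,
$$f-\Phi(f)=Y\jv f+\Phi^*(s).$$
Integration by parts and the isotropy of $f$ give
$$\int\Phi^*(s)\,dv=-\frac13\int v\cdot\nabla_v\Phi^*(s)\,dv=\frac Y3\int\frac{|v|^2}{\jv}f\,dv=Yp .$$
Thus $b=Y(\rho+p)$. By \eqref{E}, $\lambda'+\mu'=4\pi re^{2\lambda}(\rho+p)$. Hence
$$(e^\lambda Y)'=4\pi re^{3\lambda}b=(\lambda'+\mu')\,e^\lambda Y,$$
and so $Y'/Y=\mu'$. This says that $y=-\ln Y$ solves \eqref{ode}, with $\kappa=-\ln Y(0)\le CM^{2/3}$. Finally $\kappa>0$, because $y$ is nonincreasing and $f\ne0$.
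\end{proof}

We need the behavior of the family $f_\kappa$ in the Newtonian limit. The rescaling below is standard, compare \cite{HR2}.

\begin{lem}\label{family}
There is $\kappa_0\in(0,1)$ such that, for $0<\kappa\le\kappa_0$, problem \eqref{ode} has exactly one solution with $2m<r$, and $f_\kappa$ has compact support. The function $\kappa\mapsto\M(f_\kappa)$ is continuous and strictly increasing on $(0,\kappa_0]$, and it tends to $0$ as $\kappa\to0$.
\end{lem}

\begin{proof}
The functions $g$ and $h$ vanish for $y\le0$. For $y>0$,
\begin{align*}
g(y)&=4\pi\int_1^{e^y}u^2(u^2-1)^{1/2}\varphi(1-e^{-y}u)\,du,\\
h(y)&=\frac{4\pi}3\int_1^{e^y}(u^2-1)^{3/2}\varphi(1-e^{-y}u)\,du .
\end{align*}
Let $n=k+\frac32\in(\frac32,3)$. The substitution $u=1+(e^y-1)t$ turns the argument of $\varphi$ into $(1-e^{-y})(1-t)$. By \eqref{phi} it follows that
$$g(y)=y^ng_1(y),\qquad h(y)=y^{n+1}h_1(y)\qquad\text{on }[0,1],$$
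with $g_1,h_1$ positive and of class $C^1$. Put
$$r=\kappa^{(1-n)/2}s,\qquad y=\kappa z(s),\qquad m=\kappa^{(3-n)/2}\nu(s).$$
Solutions of \eqref{ode} are nonincreasing, so $z\le1$. With $z_*=\min\{\max\{z,0\},1\}$, the problem becomes $z(s)=1-\int_0^sF_\kappa[z]$, where
$$F_\kappa[z](s)=\frac{\nu/s^2+4\pi\kappa s\,z_*^{n+1}h_1(\kappa z_*)}{1-2\kappa\nu/s},\qquad\nu(s)=4\pi\int_0^st^2z_*^n\,g_1(\kappa z_*)\,dt .$$

Fix $R>0$. For small $\kappa\ge0$ the denominator is at least $\frac12$ on $[0,R]$, whatever the continuous function $z$. On that interval,
$$\big|F_\kappa[z](s)-F_{\tilde\kappa}[\tilde z](s)\big|\le C_R\Big(\sup_{[0,s]}|z-\tilde z|+|\kappa-\tilde\kappa|\Big).$$
By Picard iteration and Gronwall's lemma there is a unique solution $(z_\kappa,\nu_\kappa)$ on $[0,R]$, and it is Lipschitz in $\kappa$ for the uniform norm.

For $\kappa=0$ we have the Lane--Emden equation, whose solution $z_0$ is defined on $[0,\infty)$ and strictly decreasing. It has a zero, by the following argument from \cite{RaR}. If $z_0>0$ everywhere, then $z_0(s)\ge\int_s^\infty\nu_0t^{-2}dt\ge\nu_0(s)/s$. Hence $\nu_0'\ge c\,\nu_0^ns^{2-n}$. Since $1<n<3$, $\nu_0$ would blow up at a finite $s$, which is absurd.

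Choose $R$ with $z_0(R)<0$. Then $z_\kappa(R)<0$ for small $\kappa$. Beyond $R$ the solution continues as a vacuum solution, so $f_\kappa$ has compact support and
$$\M(f_\kappa)=\kappa^{(3-n)/2}\nu_\kappa(R).$$
The function $\kappa\mapsto\nu_\kappa(R)$ is Lipschitz and positive near $\kappa=0$. Thus $\ln\M(f_\kappa)$ is locally Lipschitz, with derivative $\frac{3-n}{2\kappa}+O(1)$ a.e. This is positive for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT1}]
Choose $0<M_1<\min\{M_0,\M(f_{\kappa_0})\}$ such that $CM_1^{2/3}\le\kappa_0$, with $C$ as in Proposition \ref{EL}. Define $\kappa_1\in(0,\kappa_0)$ by $\M(f_{\kappa_1})=M_1$. The first assertion follows from Lemma \ref{family}.

Let $0<\kappa<\kappa_1$ and $M=\M(f_\kappa)$. By Lemmas \ref{scaling} and \ref{main-abs}, every minimizing sequence has a subsequence converging in $L^1$ to a minimizer. By Proposition \ref{EL}, any minimizer equals $f_{\kappa'}$ for some $\kappa'\in(0,\kappa_0]$. Its mass is $M$, so $\kappa'=\kappa$ by Lemma \ref{family}. As the limit is unique, the whole sequence converges.
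\end{proof}

\section{The orbital stability}

We use the following theorem of Rein and Rendall \cite[Sections 2 and 3]{RR92}. Let $\mathring f\in C^1_c(\R^6)$ be nonnegative and spherically symmetric, with $2m/r<1$. Then \eqref{V}--\eqref{E} has a unique regular solution with $f(0)=\mathring f$ on a maximal interval $[0,T)$. Here $f$ is of class $C^1$ and is constant along the characteristics of \eqref{V}, its support is compact locally uniformly in $t$, and $\lambda\in C^2$, $\mu,\mu'\in C^1$. The remaining Einstein equations hold:
\begin{equation}\label{E3}
\dot\lambda=-4\pi re^{\lambda+\mu}j,
\end{equation}
\begin{equation}\label{E4}
e^{-2\lambda}\Big(\mu''+(\mu'-\lambda')\big(\mu'+\tfrac1r\big)\Big)-e^{-2\mu}\Big(\ddot\lambda+\dot\lambda(\dot\lambda-\dot\mu)\Big)=4\pi q .
\end{equation}
Moreover, $T=\infty$ if
$$P(t)=\sup\{|v|:(x,v)\in\operatorname{supp}f(t)\}$$
is bounded on $[0,T)$. Negative times are covered by the symmetry $(t,v)\mapsto(-t,-v)$.

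By \eqref{E3}, $\dot m=-4\pi r^2e^{\mu-\lambda}j$, so $\M$ is conserved. The vector field in \eqref{V}, multiplied by $e^\lambda$, is divergence free in $(t,x,v)$. Hence, if $\mathring f\le A$, the integral $\iint e^\lambda(\Phi(f)-f)$ is conserved, and so is $I$.

Along a characteristic $L$ is constant. Wherever $r>0$, the variables $r$ and $w$ solve
\begin{equation}\label{char}
\frac{dr}{dt}=\beta\,\frac w\gamma,\qquad\frac{dw}{dt}=-\dot\lambda w-\beta\mu'\gamma+\frac{\beta L}{r^3\gamma},
\end{equation}
where
$$\beta=e^{\mu-\lambda},\qquad\gamma=\sqrt{\sigma^2+|v|^2},\qquad|v|^2=w^2+L/r^2,$$
and $\sigma=1$. With Section 5 in mind, we allow any rest mass $\sigma\in[0,1]$.

\begin{lem}\label{key}
Let $M_0$ be small enough. Consider a regular solution of mass $0<M\le M_0$ such that $f(t)\in K$ for all $t\in J=[t_1,t_2]$. Let $(r,w)$ solve \eqref{char} on $J$ for some $L\ge0$ and $\sigma\in[0,1]$, with $r>0$ and $\frac12\le|v|\le1$. Then
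$$|\gamma(t_2)-\gamma(t_1)|\le CM^{2/3}.$$
The constant does not depend on the length of $J$.
\end{lem}

\begin{proof}
Put $\delta=M^{2/3}$. By \eqref{metric} we may assume $\frac12\le\beta\le1$.

\medskip
\noindent\emph{Step 1: the boost.}
By \eqref{E}, $e^{-2\lambda}(\mu'-\lambda')/r=2m/r^3+4\pi(p-\rho)$. Hence \eqref{E4} can be written as
\begin{equation}\label{curv}
\partial_r(\beta\mu')-\partial_t(\dot\lambda/\beta)=e^{\mu+\lambda}\Big(4\pi(\rho+q-p)-\frac{2m}{r^3}\Big)=:\chi .
\end{equation}
Define
$$\Theta(t,r)=-\int_r^\infty\frac{\dot\lambda}\beta\,ds=4\pi\int_r^\infty se^{2\lambda}j\,ds,\qquad\Gamma(t,r)=\int_r^\infty\chi\,ds,$$
where we used \eqref{E3}. Lemma \ref{bounds}, applied to $u=\rho$, gives
\begin{equation}\label{TG}
|\Theta|\le C\delta,\qquad|\Gamma|\le\frac{CM}{(M^{1/3}+r)^2},\qquad r|\Gamma|\le C\delta .
\end{equation}
We have $\partial_r\Theta=\dot\lambda/\beta$. Since $\beta\mu'\to0$ as $r\to\infty$, \eqref{curv} gives $\partial_t\Theta=\beta\mu'+\Gamma$. Along the trajectory, therefore,
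$$\frac{d\Theta}{dt}=a+\Gamma,\qquad a:=\dot\lambda\,\frac w\gamma+\beta\mu' .$$
With $D=\beta L/(r^3\gamma)\ge0$, the system \eqref{char} implies
$$\frac{dw}{dt}=-a\gamma+D,\qquad\frac{d\gamma}{dt}=-aw .$$
The term $a$ drops out of the equations for
$$\hat w=w\cosh\Theta+\gamma\sinh\Theta,\qquad\hat\gamma=\gamma\cosh\Theta+w\sinh\Theta .$$
Indeed,
\begin{equation}\label{boost}
\frac{d\hat w}{dt}=\Gamma\hat\gamma+D\cosh\Theta,\qquad\frac{d\hat\gamma}{dt}=\Gamma\hat w+D\sinh\Theta .
\end{equation}
On $J$ we have $|w|\le1$ and $\frac12\le\gamma\le\sqrt2$. Thus $|\hat w-w|+|\hat\gamma-\gamma|\le C\delta$, and $|\hat w|,|\hat\gamma|\le2$ if $M_0$ is small.

\medskip
\noindent\emph{Step 2: the particle escapes.}
By \eqref{boost} and \eqref{TG},
$$\frac d{dt}(r\hat w)=\frac\beta\gamma\Big(w\hat w+\frac L{r^2}\cosh\Theta\Big)+r\Gamma\hat\gamma\ge\frac{\beta|v|^2}\gamma-C\delta\ge\frac1{8\sqrt2}-C\delta\ge\frac1{16}$$
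for small $M_0$. Let $t_0\in J$ be the point where $|r\hat w|$ is smallest. Then $|r\hat w|\ge|t-t_0|/16$ on $J$, and so $r(t)\ge|t-t_0|/32$. By \eqref{TG},
\begin{equation}\label{intG}
\int_J|\Gamma|\,dt\le CM\int_\R\frac{dt}{(M^{1/3}+|t-t_0|/32)^2}\le C\delta .
\end{equation}

\medskip
\noindent\emph{Step 3: the change of energy.}
Since $D\ge0$, the first equation in \eqref{boost} and \eqref{intG} give
$$\int_JD\,dt\le4+C\delta .$$
The second equation in \eqref{boost} then yields
$$|\hat\gamma(t_2)-\hat\gamma(t_1)|\le2\int_J|\Gamma|\,dt+C\delta\int_JD\,dt\le C\delta .$$
As $|\hat\gamma-\gamma|\le C\delta$, the lemma follows.
\end{proof}

\begin{prop}\label{global}
Let $M_0$ be small enough. Every admissible datum with $\M(\mathring f)\le M_0$ generates a global solution, and $P(t)\le\frac34$ for all $t\in\R$. In particular $f(t)\in K$ for all $t$.
\end{prop}

\begin{proof}
We may assume $\mathring f\neq0$ and $t\ge0$. The datum satisfies $m/r\le\frac14$, so the local theory applies, and $0\le f(t)\le A$. Let $T_1\le T$ be maximal such that $P\le1$ on $[0,T_1)$. Then $T_1>0$ and $f(t)\in K$ on $[0,T_1)$.

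Suppose that a characteristic starting with $|v|\le\frac12$ reaches $|v|=\frac34$ before $T_1$. Then there is an interval $J\subset[0,T_1)$ on which $\frac12\le|v|\le\frac34$, with $|v|=\frac12$ at the left end and $|v|=\frac34$ at the right end. Across $J$ the energy $\gamma$ increases by
$$\sqrt{\sigma^2+\tfrac9{16}}-\sqrt{\sigma^2+\tfrac14}\ge\frac54-\frac{\sqrt5}2>\frac18 .$$
If $L>0$, then $r\ge\sqrt L/|v|>0$ on $J$ and Lemma \ref{key} applies. If $L=0$, the particle moves along a line through the center, with a velocity that does not vanish on $J$. It crosses the center at most once. We then apply the lemma on each side of the crossing time and use the continuity of $\gamma$. In both cases we obtain $\frac18\le CM_0^{2/3}$, which is false for small $M_0$.

Hence $P\le\frac34$ on $[0,T_1)$. The support of $f$ is transported by a continuous flow, so $T_1=T$. The continuation criterion gives $T=\infty$.
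\end{proof}

\begin{remark}
The map $f\mapsto\theta^2f(\theta t,\theta x,v)$ preserves the system and the product $\M(f)^2\|f\|_\infty$. Proposition \ref{global} thus gives global existence for all regular data supported in $\{|v|\le\frac12\}$ for which this product is below an absolute constant. This is an analogue of the condition of Glassey and Schaeffer \cite{GS} for the relativistic Vlasov--Poisson system.
\end{remark}

\begin{proof}[Proof of Theorem \ref{stabil}]
We fix $M_0$ so that all the statements above hold, and then $M_1,\kappa_1$ as in the proof of Theorem \ref{MT1}. Let $M=\M(f_\kappa)<M_1<M_0$. Admissible data close to $f_\kappa$ in $L^1$ have mass less than $M_0$. By Proposition \ref{global} their solutions are global and remain in $K$. In view of \eqref{cont}, it suffices to control $\|f(t)-f_\kappa\|_1$.

Assume that this is not possible. Then there are $\varepsilon>0$, admissible data $\mathring f_n\to f_\kappa$ in $L^1$, and times $t_n$, such that the corresponding solutions satisfy
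\begin{equation}\label{far}
\|f_n(t_n)-f_\kappa\|_1\ge\varepsilon .
\end{equation}
By the conservation laws, \eqref{cont} and Theorem \ref{MT1},
$$\M(f_n(t_n))=\M(\mathring f_n)\to M,\qquad I(f_n(t_n))=I(\mathring f_n)\to I(f_\kappa)=I_M .$$
Since $f_n(t_n)\in K$, Lemma \ref{main-abs} gives a subsequence converging in $L^1$ to a minimizer. By Theorem \ref{MT1} this minimizer is $f_\kappa$, which contradicts \eqref{far}.
\end{proof}

\section{Application to geodesic completeness}

Global existence in Schwarzschild time does not by itself exclude a black hole, because the coordinates might cover only its exterior. Lemma \ref{key} rules this out.

\begin{thm}\label{complete}
The spacetime generated by an admissible datum with $\M(\mathring f)\le M_0$ is timelike and null geodesically complete, and none of its spheres of symmetry is trapped. In particular this holds for the solutions in Theorem \ref{stabil}, if $\eta$ is small enough.
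\end{thm}

\begin{proof}
We may assume $\mathring f\ne0$. By Proposition \ref{global}, $f(t)\in K$ for all $t\in\R$. Hence $2m/r\le\frac12$, and no sphere of symmetry is trapped.

Consider a future directed causal geodesic with affine parameter $\tau$, whose tangent vector has squared length $-\sigma^2$. Set
$$\gamma=e^\mu\frac{dt}{d\tau},\qquad w=e^\lambda\frac{dr}{d\tau},\qquad L=r^4\Big|\frac{d\Omega}{d\tau}\Big|^2,\qquad|v|^2=\gamma^2-\sigma^2 .$$
Then $L$ is constant. Wherever $r>0$ we have $|v|^2=w^2+L/r^2$, and the geodesic equation, with $t$ as parameter, is \eqref{char}. After rescaling $\tau$, we may assume that $\sigma\le1$ and that $|v|\le\frac12$ at the initial point.

The argument in the proof of Proposition \ref{global} is valid for every $\sigma\in[0,1]$. It shows that $|v|\le\frac34$, and hence $\gamma\le\frac54$, at all later times. Also $|dx/dt|\le1$. On bounded intervals of $t$ the geodesic therefore stays in a compact subset of the tangent bundle, so it extends to all later $t$. By \eqref{metric},
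$$\frac{d\tau}{dt}=\frac{e^\mu}\gamma\ge c>0,$$
and so $\tau\to\infty$. Past completeness follows by time reversal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} H. Andr\'easson, Regularity results for the spherically symmetric Einstein--Vlasov system, Ann. Henri Poincar\'e 11 (2010), 781--803.

\bibitem{AK1} H. Andr\'easson, M. Kunze, Comments on the paper `Static solutions of the Vlasov--Einstein system' by G. Wolansky, Arch. Ration. Mech. Anal. 235 (2020), 783--791.

\bibitem{AK2} H. Andr\'easson, M. Kunze, Static solutions to the spherically symmetric Einstein--Vlasov system: a particle-number-Casimir approach, SIAM J. Math. Anal. 55 (2023).

\bibitem{AKR} H. Andr\'easson, M. Kunze, G. Rein, Global existence for the spherically symmetric Einstein--Vlasov system with outgoing matter, Comm. Partial Differential Equations 33 (2008), 656--668.

\bibitem{BS} J. Bellazzini, G. Siciliano, Stable standing waves for a class of nonlinear Schr\"odinger--Poisson equations, Z. Angew. Math. Phys. 62 (2011), 267--280.

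\bibitem{CL} T. Cazenave, P.-L. Lions, Orbital stability of standing waves for some nonlinear Schr\"odinger equations, Comm. Math. Phys. 85 (1982), 549--561.

\bibitem{FJS} D. Fajman, J. Joudioux, J. Smulevici, The stability of the Minkowski space for the Einstein--Vlasov system, Anal. PDE 14 (2021), 425--531.

\bibitem{GS} R. Glassey, J. Schaeffer, On symmetric solutions of the relativistic Vlasov--Poisson system, Comm. Math. Phys. 101 (1985), 459--473.

\bibitem{GR} Y. Guo, G. Rein, Stable steady states in stellar dynamics, Arch. Ration. Mech. Anal. 147 (1999), 225--243.

\bibitem{HLR} M. Had\v zi\'c, Z. Lin, G. Rein, Stability and instability of self-gravitating relativistic matter distributions, Arch. Ration. Mech. Anal. 241 (2021), 1--89.

\bibitem{HR1} M. Had\v zi\'c, G. Rein, Stability for the spherically symmetric Einstein--Vlasov system: a coercivity estimate, Math. Proc. Cambridge Philos. Soc. 155 (2013), 529--556.

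\bibitem{HR2} M. Had\v zi\'c, G. Rein, On the small redshift limit of steady states of the spherically symmetric Einstein--Vlasov system and their stability, Math. Proc. Cambridge Philos. Soc. 159 (2015), 529--546.

\bibitem{H} E. Horst, On the classical solutions of the initial value problem for the unmodified non-linear Vlasov equation II, Math. Methods Appl. Sci. 4 (1982), 19--32.

\bibitem{IT} J. R. Ipser, K. S. Thorne, Relativistic, spherically symmetric star clusters I. Stability theory for radial perturbations, Astrophys. J. 154 (1968), 251--270.

\bibitem{LMR} M. Lemou, F. M\'ehats, P. Rapha\"el, Orbital stability of spherical galactic models, Invent. Math. 187 (2012), 145--194.

\bibitem{LT} H. Lindblad, M. Taylor, Global stability of Minkowski space for the Einstein--Vlasov system in the harmonic gauge, Arch. Ration. Mech. Anal. 235 (2020), 517--633.

\bibitem{L} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The locally compact case, I and II, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984), 109--145 and 223--283.

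\bibitem{RaR} T. Ramming, G. Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case: a simple proof for finite extension, SIAM J. Math. Anal. 45 (2013), 900--914.

\bibitem{Rein} G. Rein, Stability and instability results for equilibria of a (relativistic) self-gravitating collisionless gas: a review, Classical Quantum Gravity 40 (2023), 193001.

\bibitem{RR92} G. Rein, A. D. Rendall, Global existence of solutions of the spherically symmetric Vlasov--Einstein system with small initial data, Comm. Math. Phys. 150 (1992), 561--583; Erratum, 176 (1996), 475--478.

\bibitem{RR93} G. Rein, A. D. Rendall, Smooth static solutions of the spherically symmetric Vlasov--Einstein system, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 59 (1993), 383--397.

\bibitem{W} G. Wolansky, Static solutions of the Vlasov--Einstein system, Arch. Ration. Mech. Anal. 156 (2001), 205--230.

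\bibitem{ZP} Ya. B. Zel'dovich, M. A. Podurets, The evolution of a system of gravitationally interacting point masses, Soviet Astron. 9 (1966), 742--749.

\end{thebibliography}

\end{document}
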